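\documentclass[a4paper]{article}
\usepackage{amsthm,amssymb,amsmath,enumerate}

\newtheorem{THM}{Theorem}[section]
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{DEF}[THM]{Definition}

\newcommand\R{\mathbb R}
\newcommand\Q{\mathbb Q}
\newcommand\F{\mathbb F}
\newcommand\FR{F$\mathbb R$}
\newcommand\St{\operatorname{St}}
\newcommand\End{\operatorname{End}}
\newcommand\sub{\subseteq}
\newcommand\sm{\smallsetminus}
\newcommand\seg[2]{\langle #1,#2\rangle}

\title{Tree sets and Property FW}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We use tree sets to construct a finitely presented group that acts on an $\R$-tree without a fixed point but has Property~FW: it fixes a point whenever it acts on a CAT(0) cube complex, of finite or infinite dimension. Thus FW does not imply~\FR. This remains so for hyperbolic groups.

Our group belongs to a family indexed by a real slope. The members of irrational slope have~FW, while those of rational slope split.

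We deduce that FW, unlike Kazhdan's Property~(T), is neither open in the space of marked groups nor semi-decidable from finite presentations.
\end{abstract}

\section{Introduction}\label{sec:intro}

Several fixed point properties of groups concern spaces in which the distance between two points is the amount of separations between them. A~countable group has Property
\begin{itemize}\itemsep=0pt
\item FA if all its actions on graph trees have bounded orbits;
\item \FR\ if all its isometric actions on $\R$-trees do;
\item FW if all its actions on CAT(0) cube complexes do~\cite{Cor};
\item (T) if and only if all its actions on spaces with measured walls do~\cite{CDH,CMV}.
\end{itemize}
In the first two cases the separations are nested, while in the other two they may cross. For FA and FW they are counted, while for \FR\ and (T) they are measured. So (T) implies both \FR\ and~FW, each of which implies~FA. Of the other conceivable implications, all but one are known to fail:
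\begin{itemize}\itemsep=0pt
\item the Euclidean triangle reflection groups have \FR\ but not~FW;
\item ${\rm SL}_2(\mathbb Z[\sqrt2])$ has FW but not~(T), as Cornulier~\cite{Cor2} observed;
\item there are finitely generated groups with FA but not~\FR, by the work of Dunwoody and Minasyan~\cite{DM,Min} on a question of Shalen.
\end{itemize}

The remaining question is whether FW implies~\FR; see~\cite{LS}. It asks whether nested separations that are measured can always be traded for separations that are counted, if we allow the latter to cross in any way they like. This is also the case of rank one in the problem of passing from actions on median spaces to actions on cube complexes~\cite{CDH}. The trade is possible for stable actions of finitely presented groups~\cite{BF}. It is not always possible if the cube complex has to be finite-dimensional; see the discussion of Minasyan's groups in~\cite{Fio}. But that is a severe restriction: Thompson's group~$V\!$, for example, fixes a point in every finite-dimensional CAT(0) cube complex, and yet acts properly on an infinite-dimensional one~\cite{Gen}.

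Our aim is to answer this question in the negative. The same construction shows that two basic theorems about~(T) have no analogue for~FW. These are Shalom's theorem~\cite{Sha} that every discrete group with~(T) is a quotient of a finitely presented group with~(T), and Ozawa's theorem~\cite{Oza} that the finite presentations of groups with~(T) can be enumerated by an algorithm. We prove the following:
\begin{itemize}\itemsep=0pt
\item Some finitely presented group with FW acts on an $\R$-tree without a fixed point.%
\footnote{Since FW implies FA, this is incompatible with the main assertion of the preprint~\cite{Dun12}. We use no result from that preprint.}
It can be chosen torsion-free and hyperbolic (Theorem~\ref{main}).
\item Some finitely generated group with FW is not a quotient of any finitely presented group with~FW, or even with~FA (Theorem~\ref{notopen}).
\item No algorithm enumerates the finite presentations of the groups with~FW. The same holds for FA, and for every property between the two (Theorem~\ref{notre}).
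\end{itemize}
The second statement was known with FA in place of~FW~\cite{DM}. The corresponding statement for \FR\ is false~\cite{Sta}.

Our approach is that of Diestel's {\em tree sets\/}~\cite{Die}, which go back to Dunwoody's protrees~\cite{Dun97}. The idea is to describe a tree-like structure by its separations alone, and to obtain its points afterwards as consistent orientations of these separations. For us this has two advantages. The separations can be read off from a group presentation, with no need for normal forms or for limits of trees. And it makes no difference whether they are arranged discretely or densely, so one construction serves for a whole family of groups, indexed by a real number~$\alpha>0$.

Each of these groups contains a copy of~$\mathbb Z^2$ that translates a line by $1$ and~$\alpha$, a reflection~$w$ of this line, and a subgroup~$K$ that fixes half of it. We arrange that $K$ is conjugated into itself by all the elements of a half-plane in~$\mathbb Z^2$, and that $w$ lies in the group generated by $K$ and~$wKw$. If $\alpha$ is irrational, this leaves no room for any separations that can be counted.

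Irrational half-planes of this kind are familiar from the Bieri--Neumann--Strebel invariants of groups of piecewise linear homeomorphisms~\cite{BNS}, which suggested their use here. Our tree sets are close to the leaf spaces of Levitt and Paulin~\cite{LP}, and a dense translation group~$\mathbb Z^2$ also occurs in Dunwoody's rectangle groups; see~\cite{Dun12}. For $K$ we use elementary matrices over a ring of operators. Chatterji and Kassabov~\cite{CK} have used such matrix groups to construct finitely presented groups with other strong fixed point properties.

Section~\ref{sec:basics} has the definitions we need. In Section~\ref{sec:treesets} we build our tree sets, and in Section~\ref{sec:FW} we prove a criterion for~FW. Section~\ref{sec:groups} provides groups to which both apply. In Section~\ref{sec:examples} we derive our three theorems by choosing~$\alpha$ in three ways.

\section{Measured tree sets and commensurated sets}\label{sec:basics}

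We write $+$ for the symmetric difference of sets. By a {\em separation\/} of a set~$X$ we mean a partition of~$X$ into two non-empty {\em sides\/}. Two separations are {\em nested\/} if some side of one is disjoint from some side of the other.

If $S$ is a set of pairwise nested separations of~$X$, then their orientations form a regular tree set in the sense of~\cite{Die}, and all regular tree sets arise in this way \cite[Section~5]{Die}. We shall call $S$ itself a {\em tree set\/} on~$X$. Every $x\in X$ orients $S$ consistently, by choosing the sides that contain it. We write $S(x,y)$ for the set of separations which $x$ and~$y$ orient differently. Thus, $S(x,y)+S(y,z)=S(x,z)$.

To get from tree sets to trees we use a theorem of Chiswell \cite[Ch.~2, Theorem~4.6]{Chi}. Let $G$ be a group, and let $\ell\colon G\to\R$ satisfy $\ell(1)=0$ and $\ell(g^{-1})=\ell(g)$ for all~$g$. Suppose that $c(g,h):=\frac12\big(\ell(g)+\ell(h)-\ell(g^{-1}h)\big)$ satisfies
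$$c(g,h)\ge\min\{c(g,k),c(h,k)\}\qquad\text{for all }g,h,k\in G.$$
Then $G$ acts isometrically on an $\R$-tree with a base point which every $g$ moves by exactly~$\ell(g)$. If $c$ takes only integer values, then the same is true for a graph tree.

\begin{LEM}\label{measured}
Let a group $G$ act on a set~$X$, preserving a tree set $S$ on~$X$ and a measure $\mu$ on~$S$. Let $o\in X$ be such that $\ell(g):=\mu(S(o,go))$ is defined and finite for all $g\in G$, but unbounded. Then $G$ does not have~\FR. If all the finite values of $\mu$ are integers, then $G$ does not have~FA.
\end{LEM}

\begin{proof}
Clearly $\ell(1)=0$ and $\ell(g^{-1})=\ell(g)$. With $S_g:=S(o,go)$ we have $\ell(g^{-1}h)=\mu(S_g+S_h)$, and hence $c(g,h)=\mu(S_g\cap S_h)$. If this is less than both $c(g,k)$ and~$c(h,k)$, there exist $s\in (S_g\cap S_k)\sm S_h$ and $s'\in(S_h\cap S_k)\sm S_g$. Then $s$ separates $\{o,ho\}$ from $\{go,ko\}$, while $s'$ separates $\{o,go\}$ from $\{ho,ko\}$. This is impossible, as $s$ and $s'$ are nested. So Chiswell's theorem applies.
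\end{proof}

For FW we work with the following equivalent definition, which does not mention cube complexes. If $G$ acts on a set~$\Omega$, then $B\sub\Omega$ is {\em commensurated\/} if $B+gB$ is finite for every $g\in G$.

\begin{DEF}
A group has {\em Property FW} if, whenever it acts on a set~$\Omega$, every commensurated subset of~$\Omega$ differs by a finite set from an invariant subset.
\end{DEF}

In an action on a CAT(0) cube complex, such as a graph tree, the half-spaces containing a given vertex form a commensurated set. So FW implies that the orbits are bounded. See~\cite{Cor} for the converse, and for the fact that there is then a fixed point. Our next lemma is also well known~\cite{Cor}.

\begin{LEM}\label{TFW}
\begin{enumerate}[\rm(i)]\itemsep=0pt
\item Groups with {\rm(T)} have FW.
\item If $M$ is normal in~$\Gamma$, and both $M$ and $\Gamma/M$ have FW, then so does~$\Gamma$.
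\end{enumerate}
\end{LEM}

\begin{proof}
Let $B\sub\Omega$ be commensurated.

(i) The group acts isometrically on the real affine Hilbert space $1_B+\ell^2(\Omega)$, so it fixes some point~$f$ \cite[Theorem~2.12.4]{BHV}. The set on which $f>\frac12$ is invariant and differs finitely from~$B$.

(ii) We may assume that $B$ is $M$-invariant. Then so is every finite set $B+gB$. These sets therefore lie in the union $\Omega'$ of the finite $M$-orbits, and $B\sm\Omega'$ is $\Gamma$-invariant. Now apply FW for $\Gamma/M$ to the image of $B\cap\Omega'$ in the set of finite $M$-orbits, and lift the resulting invariant set to~$\Omega'$.
\end{proof}

\section{Tree sets from presentations}\label{sec:treesets}

For the rest of this paper, $\Lambda$ is the free abelian group on $t_1$ and~$t_2$, written multiplicatively, and $N=\Lambda\rtimes\langle w\rangle$ is its extension by an involution~$w$ with $w\lambda w=\lambda^{-1}$ for all $\lambda\in\Lambda$. Every real number $\alpha>0$, which we call a {\em slope\/}, defines a homomorphism
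$$\chi\colon\Lambda\to\R,\qquad t_1^mt_2^n\mapsto m+n\alpha,$$
and an action of $N$ on~$\R$ by $\lambda\cdot x=x+\chi(\lambda)$ and $w\cdot x=-x$.

Suppose we are given countable groups $K$ and~$P$, a homomorphism $K\to P$, endomorphisms $\varphi_1,\varphi_2$ of~$K$, and an element $w\in P$ with $w^2=1$. Let
\begin{equation}\label{G}
G:=\big\langle\, P,t_1,t_2\ \big|\ t_1t_2=t_2t_1,\ \ wt_iw=t_i^{-1},\ \ kt_i=t_i\varphi_i(k)\,\big\rangle,
\end{equation}
where $i=1,2$ and $k$ ranges over~$K$. Each of $K$, $P$ and~$N$ maps naturally to~$G$. We use the same names for their elements and the images of these, although the maps need not be injective.

\begin{DEF}
A {\em model of slope~$\alpha$} for $G$ is an action of~$G$ on some set with distinct points $y_r$ $(r\in\R)$ such that $\nu y_r=y_{\nu\cdot r}$ for all $\nu\in N$, and $K$ fixes $y_r$ whenever $r>0$.
\end{DEF}

A model need not be tree-like in any way. We shall see, however, that its mere existence makes $G$ act on a tree set. Let us assume for this section that $G$ has a model of slope~$\alpha$.

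We begin with the separations, and find the set they separate afterwards. The sets $D:=\Q+\Q\alpha$ and $I:=\R\sm D$ are $N$-invariant and dense in~$\R$. Let $S$ be the quotient of $G\times I$ by the equivalence relation generated by the {\em moves\/}
\begin{equation}\label{moves}
(g\nu,r)\sim(g,\nu\cdot r)\quad(\nu\in N),\qquad\quad (gk,r)\sim(g,r)\quad(k\in K,\ r>0).
\end{equation}
Then $G$ acts on $S$ by left multiplication. Writing $s_r$ for the class of~$(1,r)$, we have $\nu s_r=s_{\nu\cdot r}$, and $K$ fixes $s_r$ if $r>0$. The map $(g,r)\mapsto gy_r$ is constant on equivalence classes, so {\em the $s_r$ are distinct\/}. This is our only use of the model.

For $x,y\in D$ let $\seg xy$ be the set of all $s_r$ with $r\in I$ between $x$ and~$y$. As the $s_r$ are distinct, we have $\seg xy+\seg yz=\seg xz$.

Think of a set $Z\sub S$ as an orientation of~$S$, the one that differs from some reference orientation precisely on~$Z$. Our group should move the reference orientation too, so we have to twist its obvious action on these sets.

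\begin{LEM}\label{twist}
There is an action $*$ of $G$ on the subsets of~$S$ such that
$$p*Z=pZ\quad(p\in P)\qquad\text{and}\qquad\nu*Z=\seg0{\nu\cdot0}+\nu Z\quad(\nu\in N).$$
It satisfies $(g*Z)+(g*Z')=g(Z+Z')$ for all $g\in G$.
\end{LEM}

\begin{proof}
The first formula defines an action of~$P$. The second defines an action of~$N$, since $\seg0{\nu\cdot0}+\nu\seg0{\nu'\cdot0}=\seg0{\nu\nu'\cdot0}$. The two agree on~$w$. As $\chi(t_i)>0$, every $k\in K$ fixes $\seg0{\chi(t_i)}$, and so
$$k*(t_i*Z)=\seg0{\chi(t_i)}+kt_iZ=\seg0{\chi(t_i)}+t_i\varphi_i(k)Z=t_i*(\varphi_i(k)*Z).$$
Thus all the relations in~\eqref{G} hold. The last assertion is true for $g\in P\cup N$, and hence for all~$g$.
\end{proof}

For $x\in D$ let $o_x:=\seg0x$. Under the action~$*$,
\begin{equation}\label{points}
\nu*o_x=o_{\nu\cdot x},\qquad P\text{ fixes }o_0,\qquad K\text{ fixes }o_x\text{ for all }x\ge0.
\end{equation}
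Let $X$ be the union of the {\em lines\/} $L_g:=\{\,g*o_x\mid x\in D\,\}$ with $g\in G$. Every $s\in S$ divides $X$ into those elements that contain~$s$ and those that do not. By Lemma~\ref{twist} this is compatible with the actions of~$G$, and
\begin{equation}\label{cut}
s\text{ separates }g*o_x\text{ from }g*o_y\ \Longleftrightarrow\ s\in g\seg xy.
\end{equation}
Note that, given $s$ and~$g$, there is at most one $r$ with $s=gs_r$.

\begin{LEM}\label{nested}
In this way, $S$ is a tree set on~$X$.
\end{LEM}

\begin{proof}
By~\eqref{cut}, both sides of every $s\in S$ are non-empty. Consider distinct $s,s'\in S$, and let $(g,r)$ represent~$s'$. By~\eqref{cut}, the points $g*o_x$ with $x$ close enough to~$r$ all lie on the same side of~$s$. Since $s'$ separates some of them, $s$ and~$s'$ are distinct as separations.

This side of $s$ does not depend on the choice of~$(g,r)$. Indeed, by~\eqref{points} we have $g\nu*o_x=g*o_{\nu\cdot x}$, and $gk*o_x=g*o_x$ for all $x$ close to $r>0$. So neither of the moves~\eqref{moves} changes it. Let $C$ be the other side of~$s$. Define a side $C'$ of~$s'$ likewise, with the roles of $s$ and~$s'$ exchanged. We show that $C\cap C'=\emptyset$.

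Fix $g\in G$. Every $r\in\R$ has a neighbourhood in which either all or none of the $x\in D$ satisfy $g*o_x\in C\cap C'$. If $r\in I$ and $gs_r\in\{s,s'\}$, this is because the points $g*o_x$ with $x$ close to~$r$ avoid $C'$ or~$C$. For all other~$r$ it follows from~\eqref{cut}. As $\R$ is connected and $D$ is dense, $L_g$~thus lies inside $C\cap C'$ or avoids it.

By~\eqref{points}, $L_{g\nu}=L_g$ for $\nu\in N$, and $L_{gp}$ meets $L_g$ for $p\in P$. Since $N$ and $P$ generate~$G$, either all lines lie inside $C\cap C'$ or all avoid it. The first is impossible, because $C\ne X$.
\end{proof}

\begin{LEM}\label{measure}
There is a $G$-invariant measure $\mu$ on~$S$ with $\mu(\seg xy)=|x-y|$ for all $x,y\in D$.
\end{LEM}

\begin{proof}
For $g,h\in G$, the equation $gs_r=hs_{r'}$ defines an injective partial map $r\mapsto r'$ on~$I$. There are only countably many words in $N\cup K$, and so only countably many sequences of moves that turn a first coordinate $g$ into~$h$. Each of them applies to those $r\in I$ that lie in some open interval, and acts on these as an element of~$N$. Hence our partial map is a Borel isomorphism between Borel subsets of~$I$ that preserves Lebesgue measure.

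Call $Z\sub S$ measurable if $Z_g:=\{\,r\mid gs_r\in Z\,\}$ is a Borel set for every~$g$. By what we have just shown, $\{\,gs_r\mid r\in I'\}$ is measurable for every Borel set $I'\sub I$. Moreover, if a measurable set $Z$ lies in $S^g:=\{\,gs_r\mid r\in I\,\}$ and also in~$S^h$, then $Z_g$ and $Z_h$ have the same Lebesgue measure. The countably many sets $S^g$ cover~$S$. So there is a unique measure on~$S$ that induces Lebesgue measure on each of them, and by its uniqueness it is invariant.
\end{proof}

\begin{THM}\label{trees}
If the group $G$ in~\eqref{G} has a model of slope~$\alpha$, then it does not have~\FR. If $\alpha$ is rational, it does not even have~FA.
\end{THM}

\begin{proof}
We apply Lemma~\ref{measured} with $o=o_0$. For $p\in P$ and $\lambda\in\Lambda$ we have $S(o,p*o)=\emptyset$ and $S(o,\lambda*o)=\seg0{\chi(\lambda)}$. Every set $S(o,g*o)$ is therefore a sum of finitely many translates of sets $\seg0x$. So it suffices to find an invariant measure for which the sets $\seg0x$ have finite measure, tending to infinity with~$x$. Lemma~\ref{measure} provides one.

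If $\alpha$ is rational, pick $r_0\in I$ and use instead the measure $Z\mapsto|Z\cap Gs_{r_0}|$. Moves preserve the $N$-orbit of the second coordinate, so $s_r\in Gs_{r_0}$ if and only if $r\in N\cdot r_0$. This orbit is a union of at most two cosets of the infinite cyclic group~$\chi(\Lambda)$, so our measure is as required.
\end{proof}

\section{Fixed points from irrational slopes}\label{sec:FW}

When $\alpha$ is irrational, every orbit of separations that meets a line meets it densely. Hence no invariant part of our tree set can be counted. To establish FW we need much more, since an arbitrary commensurated set need not be related to this tree set at all. We therefore study how such a set moves under~$\Lambda$, one point at a time.

\begin{THM}\label{FW}
Let $G$ be as in~\eqref{G}, and let $\alpha$ be irrational. Assume that
\begin{enumerate}[\rm(i)]\itemsep=0pt
\item $P$ has FW and is generated by $K$ and~$wKw$;
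\item $K$ has no non-trivial finite quotient;
\item $\lambda^{-1}K\lambda\sub K$ holds in~$G$ whenever $\chi(\lambda)>0$.
\end{enumerate}
Then $G$ has FW.
\end{THM}

\begin{proof}
The map $\chi$ embeds $\Lambda$ as a dense subgroup of~$\R$; we order $\Lambda$ accordingly. Let $\Lambda^2$ be its subgroup of squares, which has index~4.

Let $G$ act on~$\Omega$, and let $B\sub\Omega$ be commensurated. By~(i) we may assume that $B$ is $P$-invariant. For $z\in\Omega$ define $f_z\colon\Lambda\to\{0,1\}$ by letting $f_z(\lambda)=1$ if and only if $z\in\lambda B$. Then
$$f_{\kappa z}(\lambda)=f_z(\kappa^{-1}\lambda)\quad(\kappa\in\Lambda)\qquad\text{and}\qquad f_{wz}(\lambda)=f_z(\lambda^{-1}).$$
Call $\kappa\in\Lambda$ a {\em centre\/} of~$z$ if $f_z$ is constant neither on $\{\lambda\mid\lambda\ge\kappa\}$ nor on $\{\lambda\mid\lambda\le\kappa\}$. We first show the following:
\begin{equation}\label{centre}
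\text{\em If $1$ is a centre of~$z$, then $P$ fixes~$z$.}
\end{equation}
Indeed, $z\in B+\lambda B$ for some $\lambda>1$. For $k\in K$ we have $k\lambda B=\lambda(\lambda^{-1}k\lambda)B=\lambda B$ by~(iii). So $K$ permutes the finite set $B+\lambda B$, and by~(ii) it fixes~$z$. As $1$ is also a centre of~$wz$, the group $K$ fixes $wz$ too. Hence $z$ is fixed by both $K$ and~$wKw$, which generate~$P$.

Call $z$ a {\em spike at\/}~$\kappa$ if $f_z$ is constant on $\Lambda\sm\{\kappa\}$ but not on~$\Lambda$. Next, we show:
\begin{equation}\label{spike}
\text{\em If $z$ is not a spike, then $f_z$ is constant on~$\Lambda^2$.}
\end{equation}

Suppose first that $z$ has two centres $\kappa<\kappa'$. Then every $\lambda$ with $\kappa\le\lambda\le\kappa'$ is a centre of~$z$. By~\eqref{centre} applied to~$\lambda^{-1}z$, the point $z$ is fixed by $\lambda w\lambda^{-1}=\lambda^2w$. It is fixed in particular by~$\kappa^2w$, and hence by $(\lambda\kappa^{-1})^2$. These elements $\lambda\kappa^{-1}$ make up the interval of~$\Lambda$ from $1$ to~$\kappa'\kappa^{-1}$, which generates~$\Lambda$ because the ordering is archimedean. So $\Lambda^2$ fixes~$z$, and $f_z$ is constant on~$\Lambda^2$.

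Suppose now that $z$ has at most one centre, and that $f_z$ is not constant. Let $\Lambda_-$ be the set of all $\kappa$ such that $f_z$ is constant on $\{\lambda\mid\lambda\le\kappa\}$, and define $\Lambda_+$ likewise with~$\ge$. These sets are closed down and up, respectively, and together they miss at most one element of~$\Lambda$. As $f_z$ is not constant they are disjoint, $\Lambda_-$~is bounded above, and $\Lambda_+$ is bounded below. In particular, neither is empty. Since $\chi(\Lambda)$ is dense, we have $\sup\chi(\Lambda_-)=\inf\chi(\Lambda_+)=:r$. So $f_z(\lambda)$ has a constant value $a$ for $\chi(\lambda)<r$, and a constant value $b$ for $\chi(\lambda)>r$.

If $a\ne b$, consider the infinitely many $\kappa\in\Lambda$ with $0<r+\chi(\kappa)<1$. The points $\kappa z$ are distinct, because the functions $f_{\kappa z}$ jump at the distinct places $r+\chi(\kappa)$. They satisfy $f_{\kappa z}(1)=a$ and $f_{\kappa z}(t_1)=b$, so they all lie in the finite set $B+t_1B$, a contradiction. Hence $a=b$, and $z$ is a spike. This proves~\eqref{spike}.

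Let $\Sigma$ be the set of spikes at~$1$. It is finite, since it lies in $B+t_1B$, and by~\eqref{centre} it is $P$-invariant. The set of spikes at~$\lambda$ is~$\lambda\Sigma$. For $1\ne\lambda\in\Lambda^2$ we thus obtain from~\eqref{spike} that
$$B+\lambda B=\{\,z\mid f_z(1)\ne f_z(\lambda)\,\}=\Sigma+\lambda\Sigma.$$
Hence the stabilizer $H$ of $B':=B+\Sigma$ contains $\Lambda^2$ as well as~$P$.

Given any $\lambda\in\Lambda$, pick $\kappa\in\Lambda^2$ with $\kappa>\lambda$. By~(iii), we have $\lambda K\lambda^{-1}\sub\kappa K\kappa^{-1}\sub H$. As this holds also for~$\lambda^{-1}$, we further have $\lambda wKw\lambda^{-1}=w\lambda^{-1}K\lambda w\sub H$. So $\lambda P\lambda^{-1}\sub H$ for all~$\lambda$, by~(i). This means that $P$ preserves each of the sets $\lambda B'$, of which there are at most four. Their union is therefore $G$-invariant, and it differs finitely from~$B$.
\end{proof}

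\section{Groups from shift operators}\label{sec:groups}

We now need groups that satisfy the premises of both Theorem~\ref{trees} and Theorem~\ref{FW}. Rings and algebras will be associative with~$1$, and algebras will be over~$\F_2$.

The {\em Steinberg group\/} $\St(R)=\St_4(R)$ of a ring~$R$ has generators $x_{ij}(a)$, for distinct $i,j\in\{1,\dots,4\}$ and $a\in R$, and relations $x_{ij}(a)x_{ij}(b)=x_{ij}(a+b)$ and
$$[x_{ij}(a),x_{jk}(b)]=x_{ik}(ab)\quad(i\ne k),\qquad [x_{ij}(a),x_{kl}(b)]=1\quad(j\ne k,\ i\ne l).$$
The elementary matrices satisfy these relations, so $\St(R)$ acts on $V^4$ for every $R$-module~$V\!$. Every map between rings that preserves sums and products, but not necessarily~$1$, induces a homomorphism of their Steinberg groups.

For a subgroup $H$ of~$\St(R)$, let $R_H$ be the set of all $a\in R$ such that $x_{ij}(a)\in H$ for all $i\ne j$. The relations show that $R_H$ is an additive group closed under products, and an ideal if $H$ is normal. Given generators of~$R$, they also allow us to write any $x_{ij}(a)$ effectively as a word in the {\em standard generators\/}, those whose argument is $1$ or a generator of~$R$.

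We use two theorems about these groups. Ershov and Jaikin-Zapirain~\cite{EJ} proved that $\St(R)$ has~(T) whenever $R$ is finitely generated. Krsti\'c and McCool~\cite{KM} proved that $\St(R)$ is finitely presented when $R$ is the free ring on $d<\infty$ generators. By our remark about ideals, imposing a relation $\rho=0$ on~$R$ amounts to imposing the relations $x_{ij}(\rho)=1$ on~$\St(R)$. Hence for every fixed~$d$ there is an algorithm that turns finite presentations of rings on $d$ generators into finite presentations of their Steinberg groups on the standard generators.

\medbreak

Let $U$ be the algebra whose twenty generators are $b_1,b_2,b_1^*,b_2^*$ and the entries of four $2\times2$ matrices $u_1,u_2,u_1^*,u_2^*$, subject to
\begin{equation}\label{U}
b_i^*b_j=\delta_{ij},\qquad u_i^*u_i=1,\qquad u_1u_2=u_2u_1,\qquad u_1^*u_2^*=u_2^*u_1^*.
\end{equation}
Let $\Pi\sub\Lambda$ be the monoid generated by $t_1$ and~$t_2$. For $\lambda=t_1^mt_2^n\in\Pi$ put $u_\lambda:=u_1^mu_2^n$ and $u_\lambda^*:=(u_1^*)^m(u_2^*)^n$. Then $u_\lambda^*u_\lambda=1$, so $e_\lambda:=u_\lambda u_\lambda^*$ is idempotent.

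With every finitely generated algebra $A$ that comes with a homomorphism $U\to A$ we associate a group~$G(A)$, as follows. Let $K:=\St(M_2(A))$. For $\lambda\in\Pi$, the map $a\mapsto u_\lambda au_\lambda^*$ on~$M_2(A)$ preserves sums and products, so it induces an endomorphism $\varphi_\lambda$ of~$K$. Note that $\varphi_\lambda\varphi_\kappa=\varphi_{\lambda\kappa}$, and put $\varphi_i:=\varphi_{t_i}$.

Let $\omega\in M_3(A)$ be the permutation matrix that swaps the first and third coordinate. In $\St(M_3(A))$ put $v_{ij}(a):=x_{ij}(a)x_{ji}(a)x_{ij}(a)$ and
$$w:=v_{12}(\omega)\,v_{12}(1)\,v_{34}(\omega)\,v_{34}(1).$$
If $a^2=1$ then, in characteristic~2, the matrix of $v_{12}(a)$ on the first two coordinates is $\left(\begin{smallmatrix}0&a\\a&0\end{smallmatrix}\right)$. So the matrix of~$w$ is ${\rm diag}(\omega,\omega,\omega,\omega)$. Let $P$ be the quotient of $\St(M_3(A))$ by the relations
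\begin{equation}\label{P}
w^2=1,\qquad w\,x_{ij}(a)\,w=x_{ij}(\omega a\omega)\quad\text{for all }i\ne j\text{ and }a.
\end{equation}
Embedding $M_2(A)$ as the upper left corner of~$M_3(A)$ yields a homomorphism $K\to P$. We let $G(A)$ be the group~\eqref{G} defined by these data.

\begin{LEM}\label{fp}
The group $G(A)$ is finitely generated and satisfies {\rm(i)} and {\rm(ii)} of Theorem~\ref{FW}. If $A$ is finitely presented then so is~$G(A)$. For every fixed~$d$, a finite presentation of $G(A)$ can be computed from a finite presentation of~$A$ on $d$ generators that include those of~$U$.
\end{LEM}

\begin{proof}
As $M_3(A)$ is a finitely generated ring, $P$~is finitely generated and has~(T), and hence~FW. Let $H$ be the preimage in $\St(M_3(A))$ of the subgroup of~$P$ generated by $K$ and~$wKw$. By~\eqref{P}, the set $M_3(A)_H$ contains both the upper left and the lower right $2\times 2$ corner. Being closed under sums and products, it is all of~$M_3(A)$. This proves~(i).

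If $H$ is a normal subgroup of finite index in~$K$, then $M_2(A)/M_2(A)_H$ is a finite ring. In this ring $b_1^*b_1=1$ makes $b_1$ invertible. Then $b_2^*b_1=0$ gives $b_2^*=0$, and so $1=b_2^*b_2=0$. Hence $H=K$, which proves~(ii).

A finite presentation of~$A$ yields finite presentations of the rings $M_2(A)$ and~$M_3(A)$ by adjoining matrix units, and thereby of their Steinberg groups. The infinite families of relations in \eqref{G} and~\eqref{P} each say that two homomorphisms defined on one of these groups agree. So it suffices to impose them on the standard generators. All these steps are effective.
\end{proof}

So far no slope has been involved. Given~$\alpha>0$, let $U_\alpha$ be the quotient of~$U$ by the entries of the matrix relations
\begin{equation}\label{Ualpha}
e_\lambda e_\kappa=e_\kappa e_\lambda=e_\lambda\qquad\text{for all }\lambda,\kappa\in\Pi\text{ with }\chi(\lambda)>\chi(\kappa).
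\end{equation}

These relations are satisfied by the shifts of a half-line. To make this precise, let $V$ be the $\F_2$-vector space with basis $\R\times\R$, and let $N$ act on this basis through the first coordinate. Split $V=V_-\oplus V_0\oplus V_+$ according to the sign of that coordinate. The three summands have the same infinite dimension.%
\footnote{This is the only reason for having a second coordinate.}
Put $E_\alpha:=V_-$. Identify $V_0$ with~$E_\alpha$ by any isomorphism, and $V_+$ with~$E_\alpha$ by means of~$w$. Then $V=E_\alpha^3$, and $w\in N$ acts on~$V$ as the matrix~$\omega$.

Let $W:=V_-\oplus V_0=E_\alpha^2$, and let $\pi\colon V\to W$ be the projection along~$V_+$. Let $u_i$ act on~$W$ as~$t_i^{-1}$, and $u_i^*$ as~$\pi t_i$. The entries of these matrices thereby act on~$E_\alpha$. Let the $b_i$ and $b_i^*$ act as the inclusions and projections of some isomorphism $E_\alpha\oplus E_\alpha\to E_\alpha$. Then \eqref{U} holds. So does~\eqref{Ualpha}, because $e_\lambda$ fixes the basis vectors $(x,y)$ of~$W$ with $x\le-\chi(\lambda)$ and kills the others. Thus, $E_\alpha$ is a $U_\alpha$-module.

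\begin{DEF}
An {\em algebra of slope~$\alpha$} is a finitely generated algebra~$A$ together with homomorphisms $U_\alpha\to A\to\End(E_\alpha)$ whose composition is this action of~$U_\alpha$.
\end{DEF}

For example, $U_\alpha$ itself is an algebra of slope~$\alpha$.

\begin{THM}\label{family}
Let $A$ be an algebra of slope~$\alpha$. Then $G(A)$ does not have~\FR. If $\alpha$ is irrational, then $G(A)$ has~FW. If $\alpha$ is rational, it does not have~FA.
\end{THM}

\begin{proof}
Let us find a model of slope~$\alpha$. As $V=E_\alpha^3$ is an $M_3(A)$-module, $\St(M_3(A))$ acts on~$V^4$. Its element $w$ acts as~$\omega$ on each factor, so the relations~\eqref{P} hold and $P$ acts on~$V^4$. Let $N$ act on $V^4$ diagonally; the two actions of~$w$ then agree. An element $a\in M_2(A)$ acts on~$V$ as~$a\pi$. Since $t_iV_+\sub V_+$, we have $\pi t_i=u_i^*\pi$ and hence
$$t_i^{-1}(a\pi)t_i=(u_iau_i^*)\pi.$$
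So the relations $kt_i=t_i\varphi_i(k)$ hold too, and $G(A)$ acts on~$V^4$.

Let $y_r\in V^4$ have the basis vector $(r,0)$ as its first component, its other components being zero. These points are distinct, and $\nu y_r=y_{\nu\cdot r}$. If $r>0$ then $\pi$ kills~$(r,0)$, so $K$ fixes~$y_r$. We thus have a model, and Theorem~\ref{trees} yields the first and the last assertion.

Now let $\alpha$ be irrational. By Lemma~\ref{fp} it remains to check (iii) of Theorem~\ref{FW}. Every element of~$\Lambda$ on which $\chi$ is positive has the form $\lambda\kappa^{-1}$ with $\lambda,\kappa$ as in~\eqref{Ualpha}. Since $u_\lambda=e_\lambda u_\lambda$ and $u_\lambda^*=u_\lambda^*e_\lambda$, these relations give $u_\lambda=e_\kappa u_\lambda$ and $u_\lambda^*=u_\lambda^*e_\kappa$. Hence
$$u_\lambda au_\lambda^*=u_\kappa\,(u_\kappa^*u_\lambda au_\lambda^*u_\kappa)\,u_\kappa^*$$
for all $a\in M_2(A)$, and so $\varphi_\lambda(K)\sub\varphi_\kappa(K)$. In $G(A)$ this says that $\lambda^{-1}K\lambda\sub\kappa^{-1}K\kappa$, which is (iii) for~$\lambda\kappa^{-1}$.
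\end{proof}

\section{Counterexamples from choices of slope}\label{sec:examples}

By Theorem~\ref{family}, the finitely generated group $G(U_{\sqrt2})$ has FW but not~\FR. For a finitely presented example we need the infinitely many relations~\eqref{Ualpha} to follow from finitely many, at the cost of some more generators.

This is a task for Higman's theorem~\cite{Hig} that every finitely generated recursively presented group embeds in a finitely presented group. The latter can be taken to have two generators, and its presentation and the embedding can be computed from an algorithm that lists the given relators; see \cite[Ch.~IV, Sections 3 and~7]{LySch}. We need a version for algebras that keeps a given module.

\begin{LEM}\label{Higman}
Let $A_0$ be an algebra given by $d$ generators and an algorithm that lists its relators. From these data one can compute a finite presentation of an algebra~$A$, on the same $d$ generators and ten more, such that the identity on the $d$ generators extends to a homomorphism $A_0\to A$ through which every action of~$A_0$ on an infinite-dimensional vector space factors.
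\end{LEM}

\begin{proof}
Let $F$ be the free algebra on the $d$ generators. Take a symbol $g$ for every elementary $3\times3$ matrix $m_g$ whose off-diagonal entry is $1$ or one of these generators. For every relator $\rho\in F$ of~$A_0$ compute a word $\sigma_\rho$ in these symbols whose value in ${\rm GL}_3(F)$ is the elementary matrix $m(\rho)$ with $\rho$ in position~$(1,2)$. Let $J$ be the group with generators~$g$ and relators~$\sigma_\rho$. Embed $J$ in a finitely presented group $H$ on two generators, and let $\hat g$ be a word representing $g$ in~$H$.

The ten new generators of~$A$ are the two generators of~$H$, their inverses, and the entries of a row~$q$ and a column~$q^*$ of length~3. The relations of~$A$ are those of the group algebra~$\F_2[H]$, together with the entries of
$$q^*q=1\qquad\text{and}\qquad \hat g\,q=q\,m_g\quad\text{for every symbol }g.$$
The second of these equations extends from symbols to group words in them. As $\sigma_\rho$ is trivial in~$H$, it yields $q=q\,m(\rho)$. Multiplying by $q^*$ on the left we obtain $m(\rho)=1$, so $\rho=0$ in~$A$. This gives our homomorphism $A_0\to A$.

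Now let $A_0$ act on an infinite-dimensional space~$E$. Then $J$ acts on $E^3$ by the matrices~$m_g$. Since $H$ is countable, the induced module $\F_2[H]\otimes_{\F_2[J]}E^3$ has the same dimension as~$E$. Identifying it with~$E$, we obtain an action of $H$ on~$E$ and a $J$-equivariant linear injection $q\colon E^3\to E$. Let $q^*$ be any linear left inverse of~$q$. These operators satisfy all the relations of~$A$.
\end{proof}

If $\alpha$ is computable, in the sense that some algorithm approximates it to any given precision, then we can list the true strict inequalities $\chi(\lambda)>\chi(\kappa)$, and hence the relations of~$U_\alpha$. Lemma~\ref{Higman} then produces a finitely presented algebra of slope~$\alpha$ on thirty generators. Note that we need not know for this whether $\alpha$ is rational.

\begin{THM}\label{main}
There is a finitely presented group that has Property~FW and acts isometrically on an $\R$-tree with unbounded orbits. It can be chosen torsion-free and hyperbolic.
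\end{THM}

\begin{proof}
Let $A$ be a finitely presented algebra of slope~$\sqrt2$. By Lemma~\ref{fp} and Theorem~\ref{family}, the group $G(A)$ is finitely presented and has FW but not~\FR.

Ollivier and Wise \cite[Theorem~1.1]{OW} proved that every finitely presented group has the form $\Gamma/M$, where $\Gamma$ is torsion-free hyperbolic and $M$ has~(T). Apply this to~$G(A)$. Then $\Gamma$ has FW by Lemma~\ref{TFW}, and it acts on the same $\R$-tree as~$G(A)$.
\end{proof}

Our second theorem comes from approximating an irrational slope by rational ones.

\begin{THM}\label{notopen}
There is a finitely generated group with FW which is not a quotient of any finitely presented group with~FA. In particular, FW is not an open property in the space of marked groups.
\end{THM}

\begin{proof}
Let $\alpha$ be irrational. Then $G:=G(U_\alpha)$ has FW, by Theorem~\ref{family}. Enumerate the pairs $(\lambda,\kappa)$ in~\eqref{Ualpha}, and let $A_n$ be the quotient of~$U$ by the relations for the first $n$ pairs. Dividing an algebra $A$ by an ideal~$\mathfrak a$ divides $G(A)$ by the normal closure of the $x_{ij}(a)$ with $a\in M_3(\mathfrak a)$. So $G$ is the direct limit of the epimorphisms $G(A_1)\to G(A_2)\to\cdots$.

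The first $n$ inequalities $\chi(\lambda)>\chi(\kappa)$ are strict, so they also hold for some rational slope~$\beta>0$. Then $U_\beta$ is a quotient of~$A_n$, and $G(U_\beta)$ is a quotient of~$G(A_n)$. By Theorem~\ref{family}, therefore, no $G(A_n)$ has~FA. Yet these groups converge to~$G$ as marked groups.

Finally, consider any epimorphism $\Gamma\to G$ with $\Gamma$ finitely presented. As $\Gamma$ has only finitely many relators, it lifts to a homomorphism $\Gamma\to G(A_n)$ for some~$n$. As $G(A_n)$ is finitely generated, this becomes surjective if we increase $n$ enough. Hence $\Gamma$ does not have~FA.
\end{proof}

Our last theorem rests on the fact that no algorithm can confirm of every computable irrational number, and of no rational one, that it is irrational.

\begin{THM}\label{notre}
Let $\mathcal P$ be any property of groups that is implied by FW and implies~FA. Then the set of finite presentations of groups with~$\mathcal P$ is $\Pi^0_2$-hard. In particular, neither this set nor its complement is recursively enumerable.
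\end{THM}

\begin{proof}
The set of Turing machines that print infinitely many outputs when started on an empty tape is $\Pi^0_2$-complete \cite[Ch.~IV]{Soa}. Given a machine, let $T$ be the set of all $n\ge1$ such that it prints an output in its $n$th step, and let
$$\alpha:=1+\sum_{n\in T}2^{-n^2}.$$
If $T$ is finite, then $\alpha$ is rational. If not, then the binary expansion of~$\alpha$ has infinitely many ones and arbitrarily long runs of zeros, so $\alpha$ is irrational.

By running the machine we can approximate $\alpha$ to any given precision. By Lemmas \ref{Higman} and~\ref{fp} we can thus compute, from the machine, a finite presentation of $G(A)$ for some algebra $A$ of slope~$\alpha$. By Theorem~\ref{family} this group has FW if $T$ is infinite, and fails to have FA otherwise. So it has $\mathcal P$ if and only if $T$ is infinite.
\end{proof}

\end{document}
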